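\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\swapnumbers
\newtheoremstyle{numpar}{6pt}{6pt}{}{}{}{\ }{ }{}
\theoremstyle{numpar}
\newtheorem{num}{\unskip}[subsection]
\theoremstyle{plain}
\newtheorem{theorem}[num]{Theorem}
\newtheorem{lemma}[num]{Lemma}
\newtheorem{prop}[num]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[num]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\Lot}{\otimes^{\mathbb{L}}}
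\newcommand{\Fc}{F^{cyc}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\calclayout

\title{Automorphy Lifting, Monodromy and Hypergeometric Motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an automorphy lifting theorem for regular $p$-adic Galois representations of CM fields, in every dimension and for every $p$. It assumes neither self-duality nor anything about the residual image. It says that the automorphy of a strongly irreducible representation depends only on its semisimplified reduction, its Hodge--Tate weights and the Jordan types of its monodromy operators.

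We deduce the Fontaine--Mazur--Langlands conjecture, with local-global compatibility at all finite places, for strongly irreducible regular representations of $G_\Q$ with symmetric weights whose reduction is a sum of characters. Applied to a family of hypergeometric motives, this gives, for every $n\geq 3$, infinitely many cohomological cusp forms on $\GL_n/\Q$ whose monodromy group contains $\SL_n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a CM field (totally real fields are allowed) and $p$ any prime. Let $\rho:G_F\to\GL_n(\Qp)$ be irreducible, geometric and regular, i.e.\ with distinct Hodge--Tate weights at each embedding. The conjectures of Fontaine--Mazur and Langlands predict that $\rho$ comes from a cohomological cuspidal representation of $\GL_n(\mathbb{A}_F)$. We attach three discrete invariants to $\rho$.
\begin{enumerate}
\item[(RR)] Residual representation: the semisimplified reduction $\overline\rho$.
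\item[(HT)] Hodge--Tate weights: the sets $\HT_\tau(\rho)$ for $\tau:F\to\Qp$.
\item[(MT)] Monodromy types: for each finite place $v$, including $v\mid p$, the Jordan type of the monodromy operator of $WD(\rho|_{G_{F_v}})$.
\end{enumerate}
A'Campo \cite{A24} used summands of the Dwork family to realise prescribed (RR) and (MT) by automorphic representations over an extension of $F$, for $n\leq5$ and certain large $p$. He deduced cases of local-global compatibility. In this paper we show that matching the three invariants is all that an automorphy lifting theorem requires.

\subsection{Galois Representations}
Fix $\iota:\Qp\cong\mathbb{C}$. We call $\rho$ \emph{strongly irreducible} if it is irreducible on every open subgroup. We call it \emph{strongly automorphic} if $\rho\cong r_\iota(\pi)$ for a cohomological cuspidal $\pi$ and
\[
\iota WD(\rho|_{G_{F_v}})^{F\text{-}ss}\cong\operatorname{rec}_{F_v}(\pi_v|\det|^{(1-n)/2})
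\]
for all finite $v$, including $v\mid p$. For example, $r_\iota(\pi)$ is strongly automorphic if $\pi$ is conjugate self-dual \cite{Car}.

\begin{theorem}[= Theorem \ref{main}]\label{A}
Let $\rho_0,\rho_1:G_F\to\GL_n(\Qp)$ be geometric, regular and strongly irreducible, with the same invariants \textup{(RR)}, \textup{(HT)} and \textup{(MT)}. If $\rho_0$ is strongly automorphic, then so is $\rho_1$.
\end{theorem}

\begin{num}
The lifting theorems known to us without self-duality in general dimension \cite{ACC,CN,Mat} require $\overline\rho$ to be absolutely irreducible and decomposed generic. They also impose a condition at $p$, such as ordinarity or lying on the same component of a crystalline deformation ring. For reducible $\overline\rho$ there are the rank two results of Skinner--Wiles and Pan \cite{SW,Pan}, with recent advances in \cite{Tho,DT,OAI}, and the conjugate self-dual ordinary results of \cite{ANT}. In Theorem \ref{A}, $\overline\rho$ may be trivial, $p$ may be $2$, and $\rho_1$ may be any de Rham representation at $p$ with the right weights and monodromy.
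\end{num}

\begin{theorem}[= Theorem \ref{FM}]\label{B}
Let $\rho:G_F\to\GL_n(\Qp)$ be geometric, regular and strongly irreducible, and let $c$ be complex conjugation on $F$. Suppose that
\begin{enumerate}
\item there is $w\in\Z$ with $\HT_{\tau c}(\rho)=w-\HT_\tau(\rho)$ for all $\tau$,
\item $\rho$ has the same monodromy type at $v$ and $cv$ for all $v$,
\item $\overline\rho$ becomes trivial over a soluble CM extension of $F$.
\end{enumerate}
Then $\rho$ is strongly automorphic.
\end{theorem}

\begin{num}
Condition (1) is necessary, by Clozel's purity lemma. Condition (2) is empty if $F$ is totally real. For $F=\Q$, condition (3) holds whenever $\overline\rho$ is a sum of characters, so we obtain an analogue in every dimension of the theorem of Skinner--Wiles and Pan. Oddness is not assumed.

The theorem also applies to $\rho=r_\iota(\pi)$. If $F$ is totally real and $r_\iota(\pi)$ is strongly irreducible and satisfies (3), then $\pi$ satisfies full local-global compatibility at every finite place. Away from $p$, results of this type under residual irreducibility are in \cite{A24,Mat}.
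\end{num}

\subsection{Families of Motives}
Non-self-dual cohomological cusp forms are hard to construct. Those in \cite{A24} live over a CM field which cannot be controlled. Over $\Q$, the examples we know of are computed ones for $n=3$ (see \cite{IKM} on a motive of van Geemen--Top) and ones obtained by functoriality \cite{RW}.

\begin{theorem}[= Theorem \ref{overQ}]\label{C}
For every $n\geq3$ there are infinitely many cuspidal representations $\pi$ of $\GL_n(\mathbb{A}_\Q)$ of weight $0$, no two of them twists of each other, such that the Zariski closure of the image of the $2$-adic Galois representation of $\pi$ contains $\SL_n$.
\end{theorem}

\subsection{The Method}

\begin{num}
Choose generators of the joint image of $\rho_0$ and $\rho_1$, and join the two matrices of each generator by a straight line. After a soluble base change, this line is a family of Galois representations modulo a large power of $p$. Adding Taylor--Wiles primes, we correct it to an exact path in the patched deformation space. That space is smooth at $\rho_0$ and its component through $\rho_0$ is automorphic, so $\rho_1$ is automorphic. This is \S\ref{s3}.

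The argument needs local families joining $\rho_0$ to $\rho_1$. At $p$ we construct them in \S\ref{s2}, after tensoring with an induced representation of large weight. We first build a family of Kisin modules, and then make it semistable using the density of $\Qp$ in $B_{dR}^+$.
\end{num}

\begin{num}
We use ideas from many sources. Patching of complexes is due to Calegari--Geraghty \cite{CG}. Ultrapatching at a characteristic zero point with degenerate reduction is developed in \cite{Pan,NT,AHTW2}. We need finiteness along a whole path rather than at one point, which is the purpose of Lemma \ref{lattice}. Congruences to high precision replace residual hypotheses in \cite{FKP,Tho}, and the correction step is close to the relative deformation theory of \cite{FKP}. The tensor product trick is due to Harris; see \cite{BLGGT,Mat}. The congruences between types in \S\ref{s42} follow \cite{Tay,Sho}.

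An essential input is the local-global compatibility for torsion classes in the recent preprints \cite{AHTW1,AHTW2,Hev}, which we state as Theorem \ref{LGC}. We do not prove that (MT) can be dropped from Theorem \ref{A}, and we prove nothing about the automorphy of a general $\overline\rho$.
\end{num}

\subsection{Conventions}\label{conv}
We write $E/\Q_p$ for a finite coefficient field, enlarged when needed, with integers $\cO$, uniformiser $\varpi$ and residue field $k$. The cyclotomic character $\epsilon$ has weight $-1$, and $\Fc=F(\mu_{p^\infty})$. A soluble extension is a tower of cyclic extensions of CM fields. We can choose one with prescribed completions at finitely many places and linearly disjoint from a given finite extension \cite[Lemma 4.1.2]{CHT}. We use the following facts.
\begin{enumerate}[(a)]
\item The representation $r_\iota(\pi)$ is de Rham with the expected weights, and local-global compatibility holds up to semisimplification at all finite places \cite{Var,AHTW1}.
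\item A Weil--Deligne representation $W$ is generic if $\operatorname{Hom}(W,W(1))=0$. There is a unique generic Frobenius-semisimple one with given semisimplification. Hence $r_\iota(\pi)$ is strongly automorphic if and only if all $WD(r_\iota(\pi)|_{G_{F_v}})^{F\text{-}ss}$ are generic \cite[\S3.1]{A24}.
\item Let $M/F$ be soluble. If $\rho|_{G_M}$ is irreducible, it is strongly automorphic if and only if $\rho$ is. If $\Ind_M^F\tau$ is irreducible and regular, it is strongly automorphic if and only if $\tau$ is. This follows from (b) and the base change and automorphic induction of Arthur--Clozel, as in \cite[Proposition 6.5.13]{ACC} and \cite[\S2.2]{BLGGT}.
\end{enumerate}

\section{Families of Local Representations}\label{s2}

\subsection{Statements}

\begin{definition}
Let $K/\Q_l$ be finite and let $X_0,X_1$ be $n$-dimensional representations of $G_K$ over $E$. They are \emph{linked} if, after enlarging $E$ and $K$, there are a connected normal affinoid $E$-algebra $\cA$, points $a_0,a_1:\cA\to E$ and a continuous $X:G_K\to\GL_n(\cA)$ whose fibre at $a_i$ is isomorphic to $X_i$. If $l=p$, we require all fibres to be semistable with the same labelled weights.
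\end{definition}

\begin{num}
Such algebras $\cA$ are domains, and they are stable under completed tensor products. If $f\in\cA$ vanishes at neither $a_i$, then $\{f\neq0\}$ is connected \cite{Con}. So both points lie in one connected component of $\{|f|\geq\varepsilon\}$ for small $\varepsilon$. We call passing to this component \emph{shrinking}. Similarly, two points of a connected normal affine variety lie in a connected affinoid subdomain.
\end{num}

\begin{lemma}\label{linkl}
If $l\neq p$ and $X_0,X_1$ have the same monodromy type, then they are linked.
\end{lemma}

\begin{proof}
Choose bases in which the two monodromy operators are the same matrix $N$. After enlarging $K$, both representations are trivial modulo $p^2$ and inertia acts through the exponential of $N$. The relation between $N$ and a Frobenius matrix $\Phi_i$ is linear in $\Phi_i$. Hence $(1-s)\Phi_0+s\Phi_1$ and $N$ define a family over $E\langle s\rangle$.
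\end{proof}

\begin{prop}\label{linkp}
Let $K/\Q_p$ contain a ramified quadratic extension $K_1$ of $\Q_p$. Let $\psi_1,\psi_2$ be de Rham characters of $G_K$ such that $\psi_i$ has weight $1$ at the embeddings extending the $i$th embedding of $K_1$, and weight $0$ at the others. Let $X_0,X_1$ be de Rham with the same labelled weights and the same monodromy type. Then, for all large even $H$, the representations $X_i\otimes(\psi_1^H\oplus\psi_2^H)$, $i=0,1$, are linked.
\end{prop}

\subsection{From Kisin Modules to Semistable Representations}

\begin{num}
Let $K/\Q_p$ have Witt ring $W$ and $K_0=W[1/p]$. Let $\pi$ be a uniformiser with minimal polynomial $\sE(u)$, and put $\fS=W[[u]]$. The ring $\fS\otimes\cO$ is a product of copies of $\cO[[u]]$. An embedding $\tau:K\to E$ determines a factor and a point $u=\tau\pi$. The \emph{type} of a matrix is the collection of its elementary divisors at these points. Types are ordered by dominance.

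By \cite{Kis06}, a lattice in a semistable representation $X$ with weights $\geq0$ gives a free $\fS\otimes\cO$-module. Its Frobenius matrix $G$ has type equal to the weights of $X$. The module $D_{st}(X)$ has Frobenius $G(0)$ and a monodromy matrix $N$.

Let $C$ be the completed algebraic closure of $K$ and put $A=\cA^\circ$. A pair $G\in M_n(\fS\hot A)$, $N\in M_n(K_0\otimes\cA)$ is \emph{admissible} if
\begin{enumerate}[(i)]
\item $\det G$ divides a power of $\sE$,
\item $G\varphi(U)=U$ has a solution $U\in\GL_n(C^\flat\otimes_{\mathbb{F}_p}A/\varpi)$,
\item $NG(0)=pG(0)\varphi(N)$.
\end{enumerate}
\end{num}

\begin{lemma}\label{algebraise}
Let $(G,N)$ be admissible over a connected normal $\cA$, of type $\leq\mu$ at every point. Suppose that its fibres at $a_0,a_1$ come from semistable representations $X_0,X_1$ of weights $\mu$. Then $X_0$ and $X_1$ are linked.
\end{lemma}

\begin{proof}
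\emph{Periods.} Choose $h$ such that $\sE^hG^{-1}$ is integral. Embed $\fS$ in $A_{inf}$ by $u\mapsto[\pi^\flat]$, and put $B^+=B^+_{max}$. As $\varphi-1$ is surjective on $C^\flat$, the solution in (ii) lifts to $U\in\GL_n(W(C^\flat)\hot A)$. Let $\mathfrak t\in A_{inf}$ be the usual element with $\varphi(\mathfrak t)=p\sE\mathfrak t/\sE(0)$. The matrices $U^{-1}$ and $\mathfrak t^hU$ are sent by $\varphi$ to their products with integral matrices. Comparing valuations modulo successive powers of $\varpi$ shows that their entries lie in $A_{inf}\hot A$.

There is a unique matrix $Y$, analytic on the open unit disc, with $Y(0)=1$ and $G\varphi(Y)=YG(0)$ (see \cite[\S2.4]{Kis08}). Put $\vartheta=\prod_{j\geq0}\varphi^j(\sE/\sE(0))$. Then $\vartheta^hY^{-1}$ is analytic and $\varphi(Y)$ is invertible along $\sE=0$. Moreover $\vartheta\mathfrak t$ is a constant multiple of Fontaine's period $t$. So $\Pi=U^{-1}Y$ and $t^h\Pi^{-1}$ have entries in $B^+\hot\cA$, and $\Pi$ is a $\varphi$-equivariant isomorphism
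\[
D\hot_{K_0}B^+[1/t]\cong V\hot B^+[1/t].
\]
Here $V=\cA^n$, and $D=(K_0\otimes\cA)^n$ has Frobenius $G(0)$.

Identify the left side with the kernel of $N$ on $D\hot B^+[1/t][\log[\pi^\flat]]$. This gives it an action of $G_K$ and an equivariant map to $D\hot B_{dR}$. At $a_i$ we recover the semistable comparison isomorphism for $X_i$ \cite[Proposition 2.1.5]{Kis06}.

\emph{The lattice.} Put $z=[\pi^\flat]-\pi$, $\Lambda_D=D\hot B_{dR}^+$ and $\Lambda=V\hot B_{dR}^+$. Then $\Lambda_D\subset\Lambda\subset z^{-h}\Lambda_D$. Since $U$ is invertible over $B_{dR}^+$, the lattice $\Lambda$ is defined over $(K\otimes\cA)[[z]]$, and it has the type of $G^{-1}$. After shrinking, $G$ has type exactly $\mu$ everywhere.

The $g\in\GL_n((K\otimes\cA)[z]/z^h)$ with $\Lambda=gz^{-\mu}\Lambda_D$ are the sections of an open subset of a vector bundle. At $a_i$ the lattice comes from a filtration, so there we can choose $g$ independent of $z$. Shrinking again, we get a section $g=\sum_{j<h}g_jz^j$ with $g_j(a_0)=g_j(a_1)=0$ for $j>0$.

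\emph{Perturbation.} Let $\mathcal E$ be the module of $\varphi$-invariants in $D\hot B^+[1/t]$ which lie in $z^{-h}\Lambda_D$. It is $G_K$-stable. The fundamental exact sequence of $p$-adic Hodge theory splits as a sequence of Banach spaces. Tensoring it with $V$ gives a split exact sequence of Banach $\cA$-modules
\[
0\to V\to\mathcal E\to z^{-h}\Lambda_D/\Lambda\to0 .
\]
By Colmez's theorem \cite{Col}, $\overline K$ is dense in the Banach algebra $B_{dR}^+/t^h$. Choose $b\in\overline K$ close to $z$, and put $K'=K(b)$, $g'=\sum g_jb^j$ and $\gamma=g'g^{-1}$. Then $\gamma$ is close to $1$. The lattice $\gamma\Lambda=g'z^{-\mu}\Lambda_D$ comes from a filtration of type $\mu$ on $D\otimes_{K_0}K'$, so it is $G_{K'}$-stable.

The module $V'=\mathcal E\cap\gamma\Lambda$ is the kernel of $e\mapsto\gamma^{-1}e\bmod\Lambda$, which is a small perturbation of a split surjection. Hence $V'$ is free of rank $n$ and its formation commutes with specialisation. As a finite submodule of $D\hot t^{-2h}B^+$ it is closed, so $G_{K'}$ acts continuously on it. Each fibre of $V'$ is $V_{st}$ of an $n$-dimensional filtered $(\varphi,N)$-module and has dimension $n$. It is therefore semistable of weights $\mu$ \cite[Proposition 4.5]{CF}. At $a_i$ we have $\gamma=1$, so the fibre is $X_i$.
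\end{proof}

\subsection{A Family of Kisin Modules}
Put $R=(\fS\otimes\cO)[1/\sE]$. Then $R/\varpi$ is a product of copies of $k((u))$.

\begin{lemma}\label{elementary}
The kernel of $\SL_n(R)\to\SL_n(R/\varpi)$ is generated by conjugates of the elementary matrices $e_{ij}(\varpi r)$, $r\in R$.
\end{lemma}

\begin{proof}
We work in one factor. If $u-\tau\pi$ divides the determinant of an integral matrix, then a row operation over $\cO$ makes one row divisible by it. So $\GL_n(R)$ is generated by $\GL_n(\cO[[u]])$ and diagonal matrices, and $\SL_n(R)$ is generated by elementary matrices.

Every unit of $k((u))$ lifts to a unit of $R$. Hence the relations in Steinberg's presentation of $\SL_n(k((u)))$ \cite[\S6]{St} hold in the quotient of $\SL_n(R)$ by the normal closure of the $e_{ij}(\varpi r)$. This quotient is therefore $\SL_n(k((u)))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linkp}]
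\emph{Normalisation.} We may enlarge $K$ and twist both $X_i$ by a power of $\epsilon$. We may also twist $X_1$ alone by an unramified character, since such a character is linked to the trivial one and we can tensor families. Assume that everything is semistable with weights $\geq0$.

Let $(\Phi_i,N_i)$ be the linearised Frobenius and the monodromy on one factor of $D_{st}(X_i)$. Write $N_1=h_1N_0h_1^{-1}$ with $h_1\in\SL_n(E)$. Then $\Phi_1=h_1\Phi_0z_1h_1^{-1}$, where $z_1$ lies in the connected group $Z$ centralising $N_0$. Let $Z^1$ be the identity component of $Z\cap\SL_n$. As $\det z_1$ is a unit, an unramified twist puts $z_1$ in $Z^1$. This condition persists when $K$ is enlarged. So we may also assume that lattices in the $X_i$ are trivial modulo $\varpi$ and that $\overline\psi_1=\overline\psi_2$. Now $\det X_0=\det X_1$, and we choose bases of the Kisin modules with $\det G_0=\det G_1$.

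\emph{A path with large poles.} Since both reductions are trivial, $\overline G_1=\overline U\,\overline G_0\varphi(\overline U)^{-1}$ for some $\overline U\in\SL_n(R/\varpi)$. Write $\overline U$ as a product of elementary matrices and multiply their off-diagonal entries by a variable $s$. This gives a path $\overline U_s$ from $1$ to $\overline U$. Lift the factors of $\overline U_s$ and of $\varphi(\overline U_s)$ separately, to get $P_s,P'_s\in\SL_n(R[s])$ with $P_0=P_0'=1$. The matrices $P_1G_0P_1'^{-1}$ and $G_1$ differ by an element of the kernel in Lemma \ref{elementary}, which we can scale by $s$ in the same way. We obtain $G_s\in\GL_n(R[s])$ joining $G_0$ to $G_1$, with constant determinant and with reduction $\overline U_s\overline G_0\varphi(\overline U_s)^{-1}$.

\emph{Adding monodromy.} Let $\Phi_s$ be the linearised Frobenius of $G_s(0)$. On $\{|s|\leq1\}\times\SL_n\times Z^1$ consider
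\[
\beta(s,h,z)=\Phi_s^{-1}h\Phi_0zh^{-1}\in\SL_n .
\]
It equals $1$ at $a_0=(0,1,1)$ and at $a_1=(1,h_1,z_1)$. By Gaussian elimination, a matrix $\beta$ in a Zariski neighbourhood of $1\in\SL_n$ is a product of elementary matrices with entries $x_j(\beta)$, where the $x_j$ are regular functions and $x_j(1)\in\Z$. Choose a connected affinoid subdomain $\operatorname{Sp}\cA$ containing $a_0,a_1$ on which the $x_j(\beta)$ are regular.

Put $\omega=(\sE(0)/\sE(u))^e$ with $e$ large. The corresponding product with entries $x_j(1)+\omega\cdot(x_j(\beta)-x_j(1))$ is $1$ modulo $\varpi$, is $1$ at $a_0$ and $a_1$, and is $\beta$ at $u=0$. Multiply by it, on the right, the factor of $G_s$ which occurs last in $\Phi_s$. We get a matrix $G$ whose linearised Frobenius at $u=0$ is $h\Phi_0zh^{-1}$. Hence $hN_0h^{-1}$ extends to a matrix $N$ satisfying (iii). After a twist by a power of $\epsilon$, the pair $(G,N)$ is admissible. Its type is a common $\lambda$ at $a_0$ and $a_1$. Elsewhere the type takes finitely many values, all with the same sum as $\lambda$ at each $\tau$.

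\emph{Restoring the type.} Let $f_i$ be the Frobenius of the Kisin module of $\psi_i$. As $K_1$ is ramified, $f_1$ and $f_2$ have the same number of zeros in each factor. So we can choose $f_1\equiv f_2\bmod\varpi$. Let $w_y\in\SL_2(\Z[y])$ be $1$ at $y=0$ and antidiagonal at $y=1$. Put
\[
\Delta=\diag(f_1^{H/2},f_2^{H/2}),\qquad S_y=\Delta w_y\Delta w_y^{-1}.
\]
Then $S_0$ is the Kisin matrix of $\psi_1^H\oplus\psi_2^H$, the matrix $S_1$ is scalar, and $S_y\equiv f_1^H\bmod\varpi$.

Let $\mu=(\lambda,\lambda+H)$. At $a_0$ and $a_1$ the type of $G\otimes S_y$ has the form $(\lambda+j,\lambda+H-j)$, which is $\leq\mu$. At $y=1$ it has the form $(\nu+H/2,\nu+H/2)$ with $\nu$ bounded, which is $\leq\mu$ for large $H$. So the type is $\leq\mu$ on the connected set
\[
\mathcal C=\{a=a_0\}\cup\{y=1\}\cup\{a=a_1\}\subset\operatorname{Sp}\cA\times\{|y|\leq1\}.
\]

Fix $J$ large. Let $\delta$ range over the unit polydisc of polynomial matrices of degree $<J\deg\sE$, and put $G^\sharp=G\otimes S_y+\varpi u\delta$. Let $\mathcal Y$ be the affinoid of points $(a,y,\delta)$ at which $G^\sharp$ has type $\leq\mu$. The map sending $(a,y,\delta)$ to $G^\sharp\bmod\sE^J$ is smooth. The jets of type $\leq\mu$ form a variety which is smooth over a product of Schubert varieties in the affine Grassmannian, and these are normal. Hence $\mathcal Y$ is normal.

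On the connected component of $\mathcal Y$ containing $\mathcal C\times\{0\}$, the pair $(G^\sharp,N\otimes1)$ is admissible. Indeed, (ii) and (iii) only involve $G^\sharp$ modulo $\varpi$ and modulo $u$, and (i) follows from Weierstrass division. Apply Lemma \ref{algebraise} to the points $(a_i,0,0)$.
\end{proof}

\section{The Automorphy Lifting Theorem}\label{s3}

\subsection{Statement}

\begin{theorem}\label{ALT}
Let $F$ be an imaginary CM field, $n\geq2$, and $\rho_0,\rho_1:G_F\to\GL_n(E)$ geometric. Suppose that
\begin{enumerate}
\item $\rho_0$ is strongly automorphic and $\overline\rho_0\cong\overline\rho_1$,
\item at every finite place, $\rho_0$ and $\rho_1$ are linked and have the same monodromy type,
\item if $\Sigma$ is the set of $\sigma\in G_{\Fc}$ such that both $\rho_0(\sigma)$ and $\rho_1(\sigma)$ have distinct eigenvalues, then $\rho_i(\Sigma)$ spans $M_n(E)$ for $i=0,1$.
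\end{enumerate}
Then $\rho_1$ is strongly automorphic.
\end{theorem}

The proof takes up this section. Let $\rho_0=r_\iota(\pi_0)$, and let $S$ be a finite set of places, stable under $c$, containing the $p$-adic places and those where some $\rho_i$ ramifies. After enlarging $E$, we can choose lattices with semisimple reduction $\overline\rho$ such that $\rho_0\equiv\rho_1\bmod\varpi^2$. Let $\Gamma$ be the image of $(\rho_0,\rho_1,\epsilon)$.

\subsection{An Approximate Path}

\begin{lemma}
There is $z\in G_F$ such that $\rho_0(z)$ and $\rho_1(z)$ are scalar and $\epsilon(z)\neq1$.
\end{lemma}

\begin{proof}
The Lie algebra of $\Gamma$ is reductive. On an open normal subgroup, each $\rho_i$ is a sum of strongly irreducible representations which are conjugate under $G_F$. Let $\chi$ run over the ratios of the determinants of two summands of the same $\rho_i$, and their conjugates over $\Q_p$. The sum over all embeddings of the Hodge--Tate weights is zero for $\chi$ but not for $\epsilon$. So $\log\epsilon$ is not a linear combination of the $\log\chi$. Hence some central element of the Lie algebra is killed by every $\chi$ and not by $\epsilon$. Exponentiate a small multiple of it.
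\end{proof}

\begin{num}
Choose finitely many topological generators of $\Gamma$. Include $z$, and include elements of $\Sigma$ which span $M_n(E)$ under both $\rho_i$. To each generator $\gamma$ attach
\[
\big((1-t)\rho_0(\gamma)+t\rho_1(\gamma),\ \epsilon(\gamma)\big)\in\GL_n(\cO\langle t\rangle)\times\Z_p^\times .
\]
Let $g_1,\dots,g_s$ be the matrices attached to the chosen elements of $\Sigma$. Shrink the disc around $t=0,1$ so that the $g_i$ span the matrix algebra and have invertible discriminants.

For $v\in S$, let $\rho_v$ be a linking family, defined on an open subgroup of $G_{F_v}$. Conjugating it by the tautological point of an affinoid subdomain of $\GL_n$, we may assume that its two fibres are equal to the restrictions of $\rho_0$ and $\rho_1$. Let $\cA$ be the completed tensor product of all these affinoid algebras, with its two points $a_0,a_1$. Passing to smaller open subgroups, assume $\rho_v\equiv1\bmod\varpi^2\cA^\circ$.

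Let $A\subset\cA$ be the closed $\cO$-subalgebra generated by finitely many elements of $\varpi\cA^\circ$. It is a complete Noetherian local domain. Taking enough elements, we can arrange that
\begin{itemize}
\item the chosen generators lie in $\GL_n(\cO)(1+\varpi M_n(A))\times\Z_p^\times$, and the $\rho_v$ take values in $1+\varpi M_n(A)$,
\item for some $a\geq1$ we have $\varpi^aM_n(A)\subset\sum_iAg_i$ and $\varpi^a\in\disc(g_i)\fm_A$ for all $i$.
\end{itemize}
Let $\fG\subset\GL_n(A)\times\Z_p^\times$ be the closed subgroup generated by the chosen generators. It surjects onto $\Gamma$. The images of $\fG$ and of the $\rho_v$ in $\GL_n(A/\varpi^j)$ are finite, because a finitely generated nilpotent torsion group is finite.

Put $I=\ker((a_0,a_1):A\to\cO^2)$ and $A_j=A/\varpi^jI$. Then $A_j$ embeds in $A/\varpi^j\times\cO^2$. Let $b$ be the valuation of $\epsilon(z)-1$, and put
\[
c_0=a+b,\qquad m=c_0+1,\qquad d=m+c_0 .
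\]
Let $\fG_d$ be the image of $\fG$ in $\GL_n(A_d)\times\Z_p^\times$. The kernel of $\fG_d\to\Gamma$ is a finite $p$-group. All these choices are made before the next base change.
\end{num}

\begin{lemma}\label{embed}
There is a soluble extension $F'/F$ such that $G_{F'}\to\Gamma$ lifts to a surjection $\theta:G_{F'}\to\fG_d$ which is unramified almost everywhere.
\end{lemma}

\begin{proof}
By induction it suffices to treat a surjection $\Gamma'\to\Gamma''$ of quotients of $\fG_d$ whose kernel $V$ is a simple $\mathbb{F}_p[\Gamma'']$-module. The Frattini subgroup of $\Gamma''$ is open. Choose an infinite tower of soluble extensions, linearly disjoint from the field cut out by the Frattini quotient, whose local degrees at all finite places are divisible by $p^\infty$. Its union has $p$-cohomological dimension $\leq1$ \cite[II, \S3.3]{SerGC}. So the obstruction in $H^2(G_F,V)$ dies over a finite layer $F'$, and $G_{F'}$ still surjects onto $\Gamma''$.

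If the resulting lift is not surjective, its image is a complement to $V$. The group $H^1(G_{F'},V)$ is infinite, by the Greenberg--Wiles formula, while $H^1(\Gamma'',V)$ is finite. Twisting by a cocycle which is not inflated from $\Gamma''$ makes the lift surjective. A lift through a finite kernel ramifies at only finitely many new places.
\end{proof}

\begin{num}\label{setup}
Make a further soluble extension, keeping $\theta$ surjective, and rename the field $F$ and the set of places above $S$ again $S$. Transport the $\rho_v$ to these places by conjugating with elements of $\fG$. We can arrange the following.
\begin{itemize}
\item $\theta$ is unramified outside $S$. For $v\in S$, the family $\rho_v$ is defined on $G_{F_v}$, and both $\theta|_{G_{F_v}}$ and $\rho_v$ are trivial modulo $\varpi^d$.
\item $\pi_0$ has Iwahori-fixed vectors everywhere, and each residue characteristic of $S$ splits in an imaginary quadratic subfield of $F$.
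\item For each $p$-adic place $v_1$ of $F^+$ there is another one $v_2$ such that the remaining $p$-adic places have total degree $>\frac12[F^+:\Q]$.
\end{itemize}
Then $\theta|_{G_{F_v}}=\rho_v$ in $\GL_n(A_d)$ for $v\in S$, since the two agree modulo $\varpi^d$ and at $a_0,a_1$. By \S\ref{conv}(c) it suffices to prove the theorem over this $F$.

Choose an odd prime outside $S$ which splits completely in $F$, and a place $u$ above it. Let $S'$ be the union of $S$ and the places above this prime. We also twist everything by the power of $\epsilon$ required in Theorem \ref{LGC}.
\end{num}

\subsection{Taylor--Wiles Primes}

\begin{num}
Let $L_0/F$ be cut out by $\theta\bmod\varpi^m$ and $\mu_{p^m}$. Let $L_1/L_0$ be the maximal abelian extension of exponent $p^m$ unramified outside $S$; it is finite. Let $\Sigma_\theta$ be the set of $\sigma\in G_{\Fc}$ with $\theta(\sigma)\in\{g_1,\dots,g_s\}$. Choose $\sigma_1,\dots,\sigma_r\in\Sigma_\theta$ representing its image in $\Gal(L_1/F)$.
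\end{num}

\begin{lemma}\label{kill}
Let $Y$ be a discrete $A/\varpi^m$-module, and let $G_{F,S}$ act on $M_n(Y)$ by conjugation through $\theta$. Let $\xi:G_{F,S}\to M_n(Y)(1)$ be a cocycle with $\tr(\theta(\sigma_j)\xi(\sigma_j))=0$ for all $j$. Then $\varpi^{c_0}$ kills the class of $\xi$.
\end{lemma}

\begin{proof}
The cocycle factors through $\Gal(L_1/F)$, so the trace vanishes for all $\sigma\in\Sigma_\theta$. If $h\in\ker\theta$, then $h\sigma\in\Sigma_\theta$ and $\xi(h\sigma)=\xi(h)+\xi(\sigma)$. As $\theta$ is surjective, $\tr(g_i\xi(h))=0$ for all $i$, and so $\varpi^a\xi(h)=0$. Thus $\varpi^a\xi$ is inflated from $\fG_d$. The generator attached to $z$ is central and acts on the coefficients by $\epsilon(z)$. So $\epsilon(z)-1$ kills $H^1(\fG_d,M_n(Y)(1))$.
\end{proof}

\begin{num}
For each large $M$ choose a set $Q_M=\{q_1,\dots,q_r\}$ of places of degree one, with distinct residue characteristics and norms $\equiv1\bmod p^{2M}$. We require Frobenius elements $\phi_j$ at $q_j$ which tend to $\sigma_j$ in $G_{F,S'}$ as $M\to\infty$. Let $\tau_j$ generate the maximal pro-$p$ quotient of the inertia group at $q_j$.
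\end{num}

\begin{prop}\label{path}
For large $M$ there is a continuous $\theta_M:G_{F,S\cup Q_M}\to\GL_n(A_M)$ such that
\begin{enumerate}[(a)]
\item $\theta_M\equiv\theta\bmod\varpi^mI$,
\item for $v\in S$, $\theta_M|_{G_{F_v}}$ is conjugate to $\rho_v$ by an element of $1+\varpi^mM_n(I)$,
\item $\theta_M(\tau_j)=1+t_j\theta_M(\phi_j)$ for some $t_j\in\varpi^mI$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $T=S\cup Q_M$ and $V=M_n(I/\varpi^mI)$. Let $\mathcal L_j\subset H^1(F_{q_j},V)$ consist of the classes whose value at $\tau_j$ lies in $I\cdot\theta(\phi_j)$. Let $H^2_c$ denote the cohomology of $G_{F,T}$ with compact supports at all places of $T$. By Poitou--Tate duality, the group
\[
\mathrm{Ob}=\operatorname{coker}\Big(\bigoplus_j\mathcal L_j\to H^2_c(G_{F,T},V)\Big)
\]
is dual to the group of $\xi\in H^1(G_{F,T},V^\vee(1))$ which annihilate every $\mathcal L_j$. Such a class is unramified at $q_j$, because $\mathcal L_j$ contains the unramified classes, and it satisfies $\tr(\theta(\phi_j)\xi(\phi_j))=0$. Lemma \ref{kill}, with $Y=(I/\varpi^mI)^\vee$, gives $\varpi^{c_0}\mathrm{Ob}=0$.

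We construct representations $\theta^{(i)}$ over $A_i$ satisfying (a)--(c) for $d\leq i\leq M$, starting with $\theta^{(d)}=\theta$. The restriction of $\theta^{(i)}$ to each place of $T$ lifts to $A_{i+m}$ in the same form. At $v\in S$, lift the conjugating matrix. At $q_j$, lift $\theta^{(i)}(\phi_j)$ and $t_j$; the tame relation holds because $q_j$ has norm $\equiv1\bmod p^{2M}$. The obstruction to a global lift which is locally conjugate to these lifts is a class $o\in H^2_c(G_{F,T},V)$, where $V=M_n(\varpi^iI/\varpi^{i+m}I)$.

Now lift $\theta^{(i)}\bmod\varpi^{i-c_0}I$ to $A_{i-c_0+m}=A_{i+1}$ instead, with the same local lifts. Since $i-c_0\geq m$, this is again a square-zero problem with module $V$, and its obstruction is $\varpi^{c_0}o$. This class lies in the image of $\bigoplus\mathcal L_j$. Changing the lifts of $\theta^{(i)}(\phi_j)$ and $t_j$ by multiples of $\varpi^{i-c_0}I$ changes the obstruction by an arbitrary element of that image. (As $t_j\in\varpi^mI$, changing the Frobenius matrix does not affect the image of $\tau_j$ at this precision.) So we can make the obstruction vanish, and we obtain $\theta^{(i+1)}$.
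\end{proof}

\subsection{The Patched Deformation Ring}

\begin{num}
Let $G_M$ be the quotient of $G_{F,S'\cup Q_M}$ obtained by replacing $\ker\overline\rho$ with its maximal pro-$p$ quotient. Every determinant lifting that of $\overline\rho$ factors through $G_M$ \cite[Lemma 3.8]{Che}. The number of topological generators of $G_M$ is bounded independently of $M$.

Let $\cG_0$ be the free profinite product of the $G_{F_v}$, $v\in S'$, and a free profinite group on symbols $\phi_j,\tau_j$ and finitely many others. Choose surjections $f_M:\cG_0\to G_M$ compatible with this notation. Fix a non-principal ultrafilter. Limits and the phrase ``most $M$'' refer to it. Let $\cG$ be the quotient of $\cG_0$ by the subgroup of limits of elements of $\ker f_M$. A continuous homomorphism from $\cG_0$ to a finite group factors through $\cG$ if and only if it factors through $f_M$ for most $M$. In $\cG$ the elements $\phi_j$ and $\tau_j$ commute. By compactness we have a representation
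\[
\theta_\infty=\lim\theta_Mf_M:\cG\to\GL_n(A),
\]
whose fibre at $a_i$ is $\lim\rho_if_M$.

A determinant is \emph{semistable} with weights in an interval $[h_1,h_2]$ if it comes from a Cayley--Hamilton algebra whose finite quotients are, at each $v\mid p$, subquotients of lattices in semistable representations with weights in that interval. This condition defines a quotient of the pseudodeformation ring \cite{WWE}, \cite[\S2]{NT}. Let $P$ be this Noetherian quotient for $\cG$ and $\overline\rho$, with an interval as in Theorem \ref{LGC} containing the weights of $\rho_0$.
\end{num}

\begin{num}
Let $A'$ be a domain generated over $A$ by the eigenvalues of the $\theta_\infty(\phi_j)$, and order these eigenvalues. Enlarging $E$, extend $a_0$ and $a_1$ to $A'$. Let $B_j$ be the localisation of
\[
\cO[x_1,\dots,x_n,y'_1,\dots,y'_n,w]/(w\disc(x)-\varpi^a)
\]
at the maximal ideal where $w=y'_i=0$ and the $x_i$ are the residual eigenvalues of $\theta_\infty(\phi_j)$. Put $y_i=1+\varpi^{a+1}y_i'$. Let $B$ be the completion of $\bigotimes_jB_j$ at its evident maximal ideal. Then $B[1/p]$ is regular of dimension $2nr$.

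Let $\mathcal R$ be the quotient of $P\hot B$ over which $\phi_j^e\tau_j^f$ has characteristic polynomial $\prod_i(X-x_{j,i}^ey_{j,i}^f)$ for all $j,e,f$. We claim that $\theta_\infty$ defines a map $\mathcal R\to A'$. By (a), the discriminant of $\theta_\infty(\phi_j)$ is a unit times some $\disc(g_i)$, which defines $w$. By (c), the eigenvalues of $\theta_\infty(\tau_j)$ lie in $1+\varpi^{a+1}IA'$, which defines the $y'_i$. By (b), the determinant is semistable, since $A$ is reduced and all fibres of $\rho_v$ are semistable \cite{Kis08}.

Let $\mathsf x_0,\mathsf x_1\in\Spec\mathcal R[1/p]$ be the images of $a_0,a_1$, and let $\xi_0,\xi_1:B\to\cO$ be the underlying points of $B$. Both $\xi_i$ kill every $y'$. Put $l_0=n[F^+:\Q]-1$.
\end{num}

\begin{lemma}\label{tangent}
The tangent space of $\mathcal R[1/p]$ at $\mathsf x_0$ has dimension at most $nr-l_0$.
\end{lemma}

\begin{proof}
As the $\rho_0(\sigma_j)$ have distinct eigenvalues, a tangent vector is determined by its determinant. Since $\rho_0$ is absolutely irreducible, this determinant comes from a first order deformation, and its Cayley--Hamilton algebra becomes a matrix algebra after inverting $p$ \cite[Theorem 2.22]{Che}. By \cite{Liu} the deformation is semistable at $p$. So the tangent space embeds in the space $\mathcal H$ of classes in $H^1(\cG,\ad\rho_0)$ which lie in $H^1_g$ at all $v\mid p$.

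Let $\mathrm{Sel}\subset H^1(G_{F,S'},\ad\rho_0)$ be defined by the same conditions at $p$ and no conditions elsewhere, and let $\mathrm{Sel}^*$ be the dual Selmer group. As $\rho_0$ is generic at every place, $H^2(F_v,\ad\rho_0)=0$ for $v\nmid p$ and $H^1_g=H^1_f$ for $v\mid p$. The Greenberg--Wiles formula gives
\[
\dim\mathrm{Sel}-\dim\mathrm{Sel}^*=1+[F:\Q]\tfrac{n(n-1)}2-n^2[F^+:\Q]=-l_0 .
\]
Let $\mathfrak z_j\cong E^n$ be the centraliser of $\rho_0(\sigma_j)$ in $M_n(E)$. Consider
\[
\mathcal H\to\bigoplus_j\mathfrak z_j\to(\mathrm{Sel}^*)^\vee .
\]
The first map is evaluation at the $\tau_j$. The second pairs $(X_j)$ with $\psi$ to give $\sum_ju_j\tr(X_j\psi(\sigma_j))$, where the units $u_j$ are the limits of those normalising the local Tate pairings.

An integral cocycle on $\cG$, reduced modulo $\varpi^i$, is a cocycle on $G_M$ for most $M$. The reciprocity law for these cocycles shows that the composite is zero. If the cocycle vanishes on the $\tau_j$, they are unramified at $Q_M$, and their limit is a class in $\mathrm{Sel}$. So the kernel of the first map embeds in $\mathrm{Sel}$.

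It remains to see that the second map is surjective. Classes in $\mathrm{Sel}^*$ are unramified outside $S$. The integral classes $\psi$ of $G_{F,S}$ with $\tr(\rho_0(\sigma_j)\psi(\sigma_j))=0$ for all $j$ form a saturated submodule. Lemma \ref{kill}, with $Y=\cO/\varpi^m$, shows that each of them is divisible by $\varpi$ modulo torsion. Hence they are all torsion, which proves the surjectivity. Thus $\dim\mathcal H\leq\dim\mathrm{Sel}+nr-\dim\mathrm{Sel}^*$.
\end{proof}

\subsection{The Patched Complex}

\begin{num}
Let $X_K$ be the locally symmetric spaces of $\GL_n/F$ and let $\mathcal V_\lambda$ be the coefficient system of $\pi_0$. Let $K$ be maximal outside $S'$, the first principal congruence subgroup at $u$, and parahoric at the other places of $S'$. For $q\in Q=Q_M$, let $J_q$ be the smallest subgroup of $p$-power index in the Iwahori subgroup. Let $K_1(Q)\subset K$ have component $J_q$ at $q$. Let $\cT_q$ be the quotient of the diagonal torus by its intersection with $J_q$. The Hecke algebra of $J_q$ contains $\cO[\cT_q]$, with universal characters $t_{q,1},\dots,t_{q,n}$ \cite[\S2.2]{ACC}. Put $\cT_Q=\prod\cT_q$. We localise throughout at the maximal ideal of the spherical Hecke algebra $\TT^{S'\cup Q}$ attached to $\overline\rho$.

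The following is a weak form of the compatibility proved in \cite[Theorem 1.6]{Hev} away from $p$ and in \cite{AHTW1} at $p$, in the setting of \cite[\S4]{AHTW2}. The hypotheses on $F$ are those of \ref{setup}.
\end{num}

\begin{theorem}[A'Campo--Hevesi--Thorne--Whitmore]\label{LGC}
After twisting $\pi_0$ by a power of the norm, there are $\delta\in\TT^{S'}$ with $\delta(\pi_0)\neq0$, an integer $e$ and an interval $[h_1,h_2]$ with the following property. For large $M$, let $\TT_M$ be the image of $\TT^{S'\cup Q_M}\otimes\cO[\cT_{Q_M}]$ in the endomorphisms of $H^*(X_{K_1(Q_M)},\mathcal V_\lambda/\varpi^M)$. There are an ideal $J_M\subset\TT_M$ with $(\varpi\delta)^eJ_M^e=0$ and a determinant of $G_{F,S'\cup Q_M}$ over $\TT_M/J_M$ such that
\begin{itemize}
\item at $v\notin S'\cup Q_M$, its Frobenius polynomial is the Hecke polynomial,
\item at $q\in Q_M$, it is the sum of the characters $t_{q,i}\circ\operatorname{Art}^{-1}$,
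\item it is semistable with weights in $[h_1,h_2]$.
\end{itemize}
\end{theorem}

The setting of \cite{AHTW2} has Iwahori level at $S'\setminus\{u\}$. The parahoric case follows by restriction and transfer, since the index is independent of $M$.

The cohomology at level $K_1(Q_M)$ need not have bounded rank. We correct this by changing the lattice separately at each Taylor--Wiles prime. Fix $q=q_j$. Put $G=\GL_n(F_q)$ and $K_q=\GL_n(\cO_{F_q})$, and let $Z_q$ be the spherical Hecke algebra. The module $\cO[G/J_q]$ is isomorphic to the universal principal series induced from $\cO[\cT_q]$, and similarly at Iwahori level (Bernstein; see \cite{Dat} for integral coefficients). In particular it is flat over $\cO[\cT_q]$.

Let $\chi:\cT_q\to(B_j/\varpi^{2M})^\times$ send $t_{q,i}\operatorname{Art}^{-1}(\phi_j)$ to $x_i$ and $t_{q,i}\operatorname{Art}^{-1}(\tau_j)$ to $y_i$. Let $\chi^0$ be the unramified $B_j$-valued character with the same $x_i$. Write $I(\chi)$ and $I(\chi^0)$ for the principal series. The spherical vector of $I(\chi^0)$ defines a map $Z_q\to B_j$. Put $\cM=\cO[G/K_q]\otimes_{Z_q}B_j$.

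\begin{lemma}\label{lattice}
The module $\cM$ is $\cO$-flat and equals the derived tensor product. For $M>a$ there is a $B_j$-linear smooth action of $G$ on $L_j=\cM/\varpi^M$ which agrees with the usual one modulo $\varpi$ and modulo $(y')$. There are equivariant maps $L_j\to I(\chi)/\varpi^M\to L_j$ with composite $\varpi^a$.
\end{lemma}

\begin{proof}
Non-zero elements of $Z_q\otimes k$ act injectively on $k[G/K_q]$. Indeed, decompose $G/K_q$ into orbits of the unipotent radical of a Borel subgroup. The leading term of a Hecke operator is then a pullback of functions along a surjection of orbits. Since $\cO[x^{\pm1}]$ is free over $Z_q$, it follows that $\varpi$, $w\disc(x)-\varpi^a$ is a regular sequence on $\cO[G/K_q]\otimes_{Z_q}\cO[x^{\pm1},y',w]$. This gives the first claim.

Modulo $\varpi^{2M}$, the Iwahori--Hecke algebra is the group algebra of $\Z^n\rtimes S_n$. So the Iwahori invariants of $I(\chi^0)$ have a basis on which, modulo $\varpi^{2M}$, the group $\Z^n$ acts by the permutations of $\chi^0$, and whose sum is the spherical vector. By Lagrange interpolation and Nakayama's lemma, the spherical vector generates $\varpi^a$ times these invariants, and hence $\varpi^aI(\chi^0)$. After inverting $p$, the map $\cM\to I(\chi^0)$ is a surjection of free modules of rank $n!$ on Iwahori invariants, so it is an isomorphism. Thus
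\[
\varpi^aI(\chi^0)\subset\cM\subset I(\chi^0).
\]
A section of $G$ over the flag variety identifies the modules $I(\chi)$ and $I(\chi^0)/\varpi^{2M}$. The two actions of an element of $G$ differ by an operator with image in $\varpi^{a+1}(y')I(\chi^0)\subset\varpi(y')\cM$. So the action on $I(\chi)$ induces one on its subquotient $\cM/\varpi^M\cM$, with the stated reductions. The two maps are induced by the inclusion and by multiplication by $\varpi^a$.
\end{proof}

\begin{num}\label{complex}
Let $G_Q=\prod_{q\in Q}\GL_n(F_q)$. Let $\mathcal P$ be the singular chain complex, with coefficients dual to $\mathcal V_\lambda$, of the adelic quotient with level $K^Q$ away from $Q$ and no level at $Q$ (with $G_Q$ discrete). For a representation $L$ of $G_Q$ put $C(L)=\mathcal P\Lot_{\cO[G_Q]}L$. Then $C(\cO[G_Q/K'_Q])$ computes homology at level $K^QK'_Q$. We normalise Hecke actions to be dual to those on cohomology. Write $C_K$ for the complex at level $K$, and put $Z_Q=\bigotimes Z_q$ and
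\[
C_M=C\Big(\bigotimes_jL_j\Big)\otimes_{\bigotimes B_j}B\ \in\ D(B/\varpi^M).
\]
By Lemma \ref{lattice}, the derived reduction of $C_M$ modulo $\varpi$ is $C_K\Lot_{Z_Q}B/\varpi$. As $Z_Q$ is a localised polynomial ring in $nr$ variables and $\varpi$ is nilpotent, $C_M$ is perfect. Its minimal model has rank and length bounded independently of $M$. The limit of these minimal models is a perfect complex $C_\infty$ over $B$.

The ultraproduct $\TT^\flat$ of the algebras $\TT^{S'\cup Q_M}$ contains $\TT^{S'}$ and acts on $C_\infty$ in $D(B)$. Let $\TT_\infty$ be the finite $B$-algebra which it generates.

For $\xi=\xi_0$ or $\xi_1$, the fibre of $C_M$ at $\xi$ is the Koszul complex of $C_K/\varpi^M$ for the $nr$ operators $T_{q,i}-\xi(T_{q,i})$. This uses the description of $L_j$ modulo $(y')$. Pass to the limit in the long exact sequences of the partial Koszul complexes. We find that $C_\infty\Lot_{B,\xi}\cO$ is obtained from $C_K$ by $nr$ successive cones, compatibly with $\TT^\flat$ on homology.
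\end{num}

\begin{prop}\label{support}
If $\pi_0^K\neq0$, then there are a quotient domain $\TT'$ of $\TT_\infty$ and a $B$-algebra map $\mathcal R\to\TT'$ such that the image of $\Spec\TT'$ contains $\mathsf x_0$ and has dimension $\geq nr-l_0$ there. For $v\notin S'$, the Hecke polynomial at $v$ in $\TT'$ is the characteristic polynomial of a limit of lifts of $\mathrm{Frob}_v$.
\end{prop}

\begin{proof}
By Franke's theorem and strong multiplicity one, the part of $H_*(C_K)[1/p]$ with the eigenvalues of $\pi_0$ is cuspidal. It is non-zero and lies in a range of degrees of length $l_0$ \cite[\S2.4]{ACC}. The Koszul operators for $\xi_0$ tend to zero on it. So $\pi_0$ and $\xi_0$ define a prime $\fp_0$ of $\TT_\infty$ at which the fibre of $C_\infty$ is non-zero and has amplitude $\leq l_0+nr$. The completion of $B[1/p]$ at $\xi_0$ is regular of dimension $2nr$. By \cite[Lemma 6.2]{CG}, $\TT_\infty$ has dimension $\geq nr-l_0$ at $\fp_0$. Let $\TT'$ be its quotient by a minimal prime contained in $\fp_0$ which realises this dimension. Then $\varpi\delta\neq0$ in $\TT'$.

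Let $T_M\in\TT^{S'\cup Q_M}\otimes\cO[\cT_{Q_M}]$ map into $J_M$. By flatness, $C(\bigotimes I(\chi)/\varpi^M)$ is a derived base change of the complex at level $K_1(Q_M)$. So a bounded power of $\varpi\delta T_M$ kills its homology in any bounded range of degrees. The maps of Lemma \ref{lattice} show that a bounded power kills $H_*(C_M)$, and hence that a bounded power is zero on $C_M$. Therefore $\lim T_M=0$ in the domain $\TT'$. We get a map to $\TT'$ from the ultraproduct of the $\TT_M/J_M$.

Let $P_0$ be the unrestricted pseudodeformation ring of $\cG_0$. Theorem \ref{LGC} gives maps $P_0\to\TT_M/J_M$, and so an $\cO$-algebra map $P_0\to\TT'$, which is automatically local. The ideals $\fm_{P_0}^i$ are finitely generated and of finite index. It follows that, for each $i$, the map $P_0\to\TT'/\fm_{\TT'}^i$ kills the kernel of $P_0\to\TT_M/J_M$ for most $M$. So the determinant over $\TT'$ factors through $\cG$ and is semistable. It has the required polynomials at $\phi_j^e\tau_j^f$ and at limits of lifts of $\mathrm{Frob}_v$. By the Chebotarev density theorem, $\fp_0$ lies over $\mathsf x_0$. Finally, $\TT'$ is finite over $B$ and hence over $\mathcal R$, which gives the dimension of the image.
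\end{proof}

\begin{proof}[Proof of Theorem \ref{ALT}]
For $v\in S'\setminus\{u\}$, let $\nu_v$ be the common monodromy type of the $\rho_i$, and let $K_v$ be the parahoric subgroup of the conjugate partition. A generic Iwahori-spherical representation has a $K_v$-fixed vector if and only if its monodromy type is $\leq\nu_v$. Indeed, if its type is $\nu$, then its Iwahori invariants correspond to the representation $\Ind_{S_\nu}^{S_n}\mathrm{sgn}$ (compare \cite[\S3.3]{A24} and \cite[\S2]{Mat}). In particular $\pi_0^K\neq0$.

By Lemma \ref{tangent} and Proposition \ref{support}, $\mathcal R$ is regular at $\mathsf x_0$, and the image of $\Spec\TT'$ is the unique irreducible component through $\mathsf x_0$. The image of $\Spec A'$ is irreducible and contains $\mathsf x_0$. So it lies in this component, and therefore so does $\mathsf x_1$.

Thus the fibre of $C_\infty$ at $\xi_1$ is non-zero at a prime of $\TT_\infty$ above $\mathsf x_1$. By the description of this fibre in \ref{complex}, the eigenvalues of $\rho_1$ occur in $H^*(X_K,\mathcal V_\lambda)[1/p]$. As $\rho_1$ is irreducible, Franke's theorem gives a cohomological cuspidal $\pi_1$ with $r_\iota(\pi_1)\cong\rho_1$ and $\pi_1^K\neq0$, as in the proof of \cite[Theorem 2.4.10]{ACC}.

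For $v\in S$, the monodromy type of $\pi_{1,v}$ is $\leq\nu_v$. Among the Weil--Deligne representations with a given semisimplification, the generic one has strictly larger monodromy type than all others. By \S\ref{conv}(a), $WD(\rho_1|_{G_{F_v}})^{F\text{-}ss}$ is therefore generic. At the other places $\pi_1$ is unramified; at $u$ this follows by repeating the argument with another $u$.
\end{proof}

\section{Applications to Galois Representations}

\subsection{Removing the Condition at \texorpdfstring{$p$}{p}}

\begin{prop}\label{stable}
Let $F$ be an imaginary CM field and let $M_0,M_1$ be abelian CM extensions of $F$. Let $\tau_i$ be a geometric, strongly irreducible representation of $G_{M_i}$. Suppose that the representations $r_i=\Ind_{M_i}^F\tau_i$ are regular and have the same invariants \textup{(RR)}, \textup{(HT)} and \textup{(MT)}. Put $e=2[M_0M_1:F]$ and suppose that
\begin{enumerate}
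\item[(E)] every element of $\Gal(M_0M_1/F)$ lifts to some $g\in G_{\Fc}$ such that $\tau_i(hg^eh^{-1})$ has distinct eigenvalues for $i=0,1$ and all $h\in G_F$.
\end{enumerate}
If $\tau_0$ is strongly automorphic, then so is $\tau_1$.
\end{prop}

\begin{proof}
Choose an imaginary quadratic field $K_1$ which is ramified at $p$ and at a prime $l$ where $F$ and the $r_i$ are unramified. Let $\psi$ be an algebraic character of $G_{K_1}$ with weights $(1,0)$, and let $H$ be large and even. Let $b$ be a large power of $p$. Choose distinct primes $l_0,l_1$ which split completely in $M_0M_1K_1(\mu_b)$ and at which the $\tau_i$ and $\psi$ are unramified. By \cite[Lemma 4.1.1]{CHT} there is a character $\nu_i$ of $G_{M_iK_1}$, of $p$-power order, which has order $b$ on inertia at one place above $l_i$ and is unramified at all other places above $l_0l_1$. Put
\[
\rho_i=\Ind_{M_iK_1}^F(\tau_i\otimes\psi^H\nu_i).
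\]
These are regular and have isomorphic reductions. On a small open subgroup, $\rho_i$ is $r_i\otimes(\psi^H\oplus\psi^{cH})$. By Lemma \ref{linkl} and Proposition \ref{linkp}, they satisfy condition (2) of Theorem \ref{ALT}.

We check condition (3). Multiplying by inertia at $l$, we can take $g$ in (E) to lie over any given element of $\Gal(M_0M_1K_1/F)$. The inertia groups above $l_i$ contain elements of $G_{\Fc}$ which act on $\rho_i$ by arbitrary block scalars $t$ with entries in $\mu_b$, and which act trivially on $\rho_{1-i}$. The matrix $\rho_i(g)$ permutes the blocks in cycles of a common length dividing $e$. By (E), the return map of each cycle has distinct eigenvalues. So $t\rho_i(g)$ has distinct eigenvalues unless the return maps of two cycles share one. This happens for a proportion at most $(\dim\rho_i)^2/b$ of the $t$.

A hyperplane in the algebra of block scalars contains a proportion at most $1/b$ of the $t$. Hence the remaining $t$ span that algebra, and the span of $\rho_i(\Sigma)$ contains each single block of $\rho_i(g)$. Condition (E) is open in $g$, and $\tau_i$ is irreducible on every open subgroup of $G_{M_i(\mu_{p^\infty})}$. So these blocks span the whole matrix algebra.

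In particular the $\rho_i$ are irreducible. By \S\ref{conv}(c), $\rho_0$ is strongly automorphic. Theorem \ref{ALT} shows that $\rho_1$ is, and \S\ref{conv}(c) shows that $\tau_1$ is.
\end{proof}

\begin{theorem}\label{main}
Let $F$ be a CM field and let $\rho_0,\rho_1:G_F\to\GL_n(\Qp)$ be geometric, regular and strongly irreducible, with the same invariants \textup{(RR)}, \textup{(HT)} and \textup{(MT)}. If $\rho_0$ is strongly automorphic, then so is $\rho_1$.
\end{theorem}

\begin{proof}
We may assume that $F$ is imaginary. The Sen operator shows that the identity component of the Zariski closure of $\rho_i(G_F)$ contains elements with distinct eigenvalues. Its centre is scalar, so the same is true of its derived group, which lies in the closure of $\rho_i(G_{\Fc})$. Hence, on the identity component of the closure of $(\rho_0,\rho_1)(G_{\Fc})$, condition (E) defines a dense open subset. Apply Proposition \ref{stable} with $M_0=M_1=F$.
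\end{proof}

\subsection{Automorphic Representations with Prescribed Monodromy}\label{s42}
We now construct starting points for the lifting theorem, by congruences with the constant function on a definite unitary group.

\begin{num}\label{hyp}
Let $M$ be an imaginary CM field which contains $\mu_{4p}$ and is unramified over $M^+$ at all finite places. Let $\mu$ be its group of $p$-power roots of unity, and let $n'\geq2$. Let $S=S_p\sqcup S_1$ be a finite set of places of $M^+$, all split in $M$, where $S_p$ is the set of $p$-adic places. Suppose that $[M^+:\Q]$, $\#S_p$ and $\#S_1$ are even. Suppose that each $M^+_w$, $w\in S$, contains a root of unity of $p$-power order at least $pn'\#\mu$. For $w\in S$ let $P_w$ be a partition of $n'$, with equal parts if $w\mid p$.
\end{num}

\begin{prop}\label{source}
For all large $\kappa$ there is a strongly automorphic $\sigma:G_M\to\GL_{n'}(\Qp)$ with the following properties.
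\begin{enumerate}
\item $\overline\sigma$ is trivial. At every embedding the weights of $\sigma$ are $\kappa(n'+1-2i)+n'-i$ for $1\leq i\leq n'$.
\item The monodromy type is $P_w$ above $w\in S$, and the monodromy is zero elsewhere.
\item The Zariski closure of the image contains $\SL_{n'}$.
\item There is a place $y$ of degree one, whose residue characteristic avoids any given finite set, at which inertia acts through a non-trivial group of pseudoreflections. The only other ramified place with that residue characteristic is $cy$.
\end{enumerate}
\end{prop}

\begin{proof}
By the parity conditions there is a definite unitary group $G/M^+$ of rank $n'$ which is the unit group of a division algebra $D_w$ at each $w\in S_p$ and is quasi-split at all other finite places. Its automorphic representations have a base change to $\GL_{n'}/M$. This is compatible with the local components at split places (through Jacquet--Langlands at $S_p$) and at unramified places. It is cuspidal if the highest weight is regular. See \cite[\S3.3]{CHT} and \cite[Theorems VI.1.1, VI.2.1]{HT}.

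\emph{Counting forms.} Let $U$ be maximal compact, and hyperspecial outside $S_p$. Every element of $p$-power order in $G(M^+)$ is central. Otherwise some power of it would generate a non-trivial extension of $M$ inside the division algebra in which the $p$-adic places split completely. So algebraic modular forms of level $U$ give an exact functor on coefficient modules $V$ on which the central roots of unity act trivially. All our modules have this property. Let $d(V)$ be the rank of the space of forms, localised at the maximal ideal of the constant function. It is additive and depends only on the class of $V/\varpi$ in the Grothendieck group.

\emph{Types.} Let $w\in S_1$. For a partition $P=(m_1,\dots,m_s)$ of $n'$ and characters $\chi_1,\dots,\chi_s$ of $k(w)^\times$, let $R_P(\chi)$ be $(-1)^{n'-s}$ times the Deligne--Lusztig character of $\GL_{n'}(k(w))$ attached to the torus of type $P$ and the character $\prod\chi_i\circ\mathrm{Norm}$. We use three standard properties.
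\begin{itemize}
\item The multiplicity of $R_P(1)$ in a generic Iwahori-spherical representation of monodromy type $\nu$ is the value of the permutation character of $S_{n'}/S_\nu$ on the class $P$. It is $\geq0$, and it is $1$ for the Steinberg representation. It is $0$ in representations which are not Iwahori-spherical.
\item If the $\chi_i$ are distinct, then a generic representation in which $R_P(\chi)$ has non-zero multiplicity has monodromy type $P$. This follows from the first property, applied to each block.
\item If the $\chi_i$ have $p$-power order, then $R_P(\chi)$ and $R_P(1)$ have the same reduction.
\end{itemize}
By \ref{hyp} we can choose distinct $\chi_{w,i}$ of $p$-power order which are trivial on $\mu$.

Let $w\in S_p$, and let $P_w$ have $j$ parts. Let $\theta_w$ be a tame character of $\cO_{D_w}^\times$ which is trivial on the centre and whose Frobenius orbit has $j$ elements. A representation of $D_w^\times$ containing $\theta_w$ has an indecomposable Weil--Deligne representation of monodromy type $P_w$. Let $V_p$ be a lattice in the tensor product of the $\theta_w$ and the algebraic representation with highest weight $(\kappa(n'+1-2i))_i$ at every embedding. Its reduction is a sum of characters. For large $\kappa$ the trivial character is one of them.

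\emph{A form which is Steinberg at $S_1$.} The multiplicity of $R_{(n')}(1)$ is an Euler--Poincar\'e characteristic. In an irreducible unitary representation it vanishes except for twists of the Steinberg representation and of the trivial one, where it is $1$ and $(-1)^{n'-1}$ \cite[Chapter XI]{BW}. By strong approximation, an automorphic representation which is one-dimensional at one place of $S_1$ is so at all of them. As $\#S_1$ is even, it follows that $d(\eta\otimes\bigotimes_{S_1}R_{(n')}(1))\geq0$ for every character $\eta$ in the reduction of $V_p$. For $\eta=1$ the constant function makes this number positive. Hence $d(V_p\otimes\bigotimes R_{(n')}(1))>0$. All forms with coefficients $V_p$ have generic components at $S_1$, so one of them is Steinberg there.

\emph{Changing the types.} Consider the finitely many extensions $M'\neq M$ of degree $\leq n'$ which are unramified outside $S$ and linearly disjoint from $M(\mu_{p^\infty})$. For each of them, choose a degree one place $y$ of $M$ which has norm $\equiv1\bmod p^2\#\mu$ and has no place of relative degree one in $M'$. This is possible by the theorems of Jordan and Chebotarev. Choose at least one place $y$, and take the residue characteristics distinct and outside the given finite set. Let $\chi_y$ be a character of $k(y)^\times$, of $p$-power order $>2$, which is trivial on $\mu$. Let $V_y(\chi_y)$ be the representation of $\GL_{n'}(k(y))$ parabolically induced from the character $\chi_y\otimes1$ of $\GL_1\times\GL_{n'-1}$. Then
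\[
d\Big(V_p\otimes\bigotimes_wR_{P_w}(\chi_w)\otimes\bigotimes_yV_y(\chi_y)\Big)=d\Big(V_p\otimes\bigotimes_wR_{P_w}(1)\otimes\bigotimes_yV_y(1)\Big).
\]
Every form contributes a non-negative amount to the right side, and the form found above contributes a positive amount. So some form contributes to the left side. Let $\sigma$ be its Galois representation. It is strongly automorphic by \cite{Car}, and it satisfies (1), (2) and (4).

\emph{The image.} As $\sigma$ is semisimple and is indecomposable at $p$, it is irreducible. As it is regular, it is induced from a strongly irreducible representation of some $G_{M'}$. Suppose that $M'\neq M$. A pseudoreflection of order $>2$ cannot permute the blocks, so $M'$ is unramified outside $S$. Frobenius at $y$ fixes the block containing the ramified line, so each $y$ has a place of relative degree one in $M'$. By our choice of the $y$, the field $M'$ contains the first layer of $M(\mu_{p^\infty})/M$. The $p$-adic places split in this layer, which contradicts indecomposability.

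So $\sigma$ is strongly irreducible. Its image contains a pseudoreflection with determinant $\neq\pm1$, and (3) follows from \cite[Theorem 1.4]{Katz}.
\end{proof}

\subsection{The Fontaine--Mazur--Langlands Conjecture}

\begin{theorem}\label{FM}
Let $F$ be a CM field and let $\rho:G_F\to\GL_n(\Qp)$ be geometric, regular and strongly irreducible. Suppose that $\rho$ satisfies conditions \textup{(1)--(3)} of Theorem \ref{B}. Then $\rho$ is strongly automorphic.
\end{theorem}

\begin{proof}
We may assume $n\geq2$. Put $b=n!$ and $n'=nb$. Let $S$ be the set of places of $F^+$ which divide $p$ or lie below a place with non-zero monodromy. After a soluble base change, $\overline\rho$ is trivial and $(F,S)$ satisfies the conditions of \ref{hyp}. Here we first adjoin $\mu_{4p}$, and then use totally real extensions which do not enlarge $\mu$.

Choose totally real cyclic extensions of $F^+$ of degrees $n$, $b$ and $b$, with $S$ split completely in the first. Take them independent of each other and of the field cut out by $\rho$ and $\epsilon$. Let $M,M_a,M_b$ be their composita with $F$.

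Let $\rho$ have monodromy type $(m_1,\dots,m_s)$ above $v\in S$; this is well defined by condition (2). For each $i$, assign to $m_i$ of the $n$ places of $M^+$ above $v$ the partition of $n'$ with all parts equal to $m_i$. Let $\sigma$ be given by Proposition \ref{source}, with $\rho$ and $MM_aM_b$ unramified at the residue characteristic of $y$. At every place, $\Ind_M^F\sigma$ has the same monodromy type as $\rho^{\oplus n'}$.

The group $\Gal(M_aM_b/F)\cong(\Z/b)^2$ has its standard irreducible projective representation of dimension $b$. By Tate's theorem this lifts to a representation $\eta$ of $G_F$ with finite image. We have $\eta=\Ind_{M_a}^F\omega$ for some character $\omega$, and $\Ind_{M_aM_b}^F\omega=\eta^{\oplus b}$. Put $M_0=MM_a$ and $M_1=MM_aM_b$.

Let $\Omega=-\Omega$ be a set of $b$ widely spaced integers. Choose algebraic characters $\psi_i$ of $G_{M_i}$ with reduction $\overline\omega$ and with the following weights. At the $nb$ embeddings of $M_0$ above $\tau$, the weights of $\psi_0$ run through $\HT_\tau(\rho)+\Omega$. At the $n'b$ embeddings of $M_1$ above $\tau$, those of $\psi_1$ run through $\HT(\sigma)+\Omega$. These infinity types exist over CM fields, by condition (1) and the symmetry of $\HT(\sigma)$. The reductions can be adjusted by finite order twists. Put
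\[
\tau_0=\sigma|_{G_{M_0}}\otimes\psi_0,\qquad\tau_1=\rho|_{G_{M_1}}\otimes\psi_1 .
\]
Both inductions to $F$ have weights $\HT_\tau(\rho)+\HT(\sigma)+\Omega$, which are distinct if $\kappa$ and the spacing of $\Omega$ are large. Both have the monodromy types of $\rho^{\oplus n'b}$. Both have reduction $(\overline\eta\otimes\Ind_M^F1)^{\oplus n'}$, up to semisimplification.

It remains to check (E). By the independence of the fields and the proof of Theorem \ref{main}, each element of $\Gal(M_1/F)$ lifts to some $g\in G_{\Fc}$ such that $\rho(g^e)$ has distinct eigenvalues. Consider the normal subgroup of $G_F$ generated by inertia at $y$. It lies in $G_{M_1(\mu_{p^\infty})}$ and acts trivially on $\rho$. By properties (3) and (4), the Zariski closure of its image in $\Ind_M^F\sigma$ contains the product of the groups $\SL_{n'}$ of all the blocks. Multiplying $g$ by a Zariski-general element of this subgroup gives (E). Now Proposition \ref{stable} shows that $\tau_1$ is strongly automorphic, and so is $\rho$ by \S\ref{conv}(c).
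\end{proof}

\section{Hypergeometric Motives over \texorpdfstring{$\Q$}{Q}}

\subsection{The Family}

\begin{num}
Let $n\geq3$ and $p=2$. Let $\chi$ be the quartic residue character of $\Q(i)$ and put $\varphi=\chi^2$. Consider the product map $f:(\mathbb{G}_m\setminus\{1\})^n\to\mathbb{G}_m$, and the Kummer sheaf $\mathcal L$ on the source with trace function $\chi(x_1)\prod_j\varphi(1-x_j)$. The complex $Rf_!\mathcal L$ is a convolution of $n$ hypergeometric sheaves of rank one. By \cite[Chapter 8]{Katz}, on $\mathbb{G}_m\setminus\{1\}$ it is an irreducible local system $\mathcal H$ of rank $n$, placed in degree $n-1$ and pure of weight $n-1$. Its hypergeometric parameters are
\[
(\tfrac14,0,\dots,0\ ;\ \tfrac34,\tfrac12,\dots,\tfrac12).
\]
Unlike the Dwork parameters of \cite{A24}, both halves have repeated entries. For $t\in\Q(i)\setminus\{0,1\}$, let $\rho_t$ be the representation of $G_{\Q(i)}$ on the fibre at $t$.
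\end{num}

\begin{lemma}\label{family}
\begin{enumerate}
\item The geometric monodromy group of $\mathcal H$ contains $\SL_n$.
\item $\rho_t$ is geometric, with weights $\{0,\dots,n-1\}$ at both embeddings.
\item $\overline\rho_t$ is trivial.
\item If $t$ is a square, $t\overline t=1$ and $\rho_t$ is irreducible, then $\rho_t$ extends to $G_\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group is infinite, since the local monodromy at $0$ has a Jordan block of size $n-1$. Neither half of the parameter is stable under a non-zero translation, and neither consists of distinct entries. So the group is primitive \cite[Theorems 5.3, 5.8]{BH}. No twist is self-dual, because the two eigenvalues at $0$ have different multiplicities and ratio $\pm i$. Apply \cite[Theorem 6.5]{BH}.

(2) The representation is a summand of $H^{n-1}_c$ of a smooth affine variety of dimension $n-1$, namely a fourfold cyclic cover of $f^{-1}(t)$. At both complex embeddings the two halves of the parameter lie in disjoint arcs of the circle. By Fedorov's formula \cite{Fed}, the Hodge numbers equal $1$ in $n$ consecutive degrees. These degrees lie in $[0,n-1]$.

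(3) Modulo $1+i$ the sheaf $\mathcal L$ is constant. So, in the Grothendieck group, $\pm\overline\rho_t$ is the compactly supported mod $2$ cohomology of $f^{-1}(t)$. By inclusion and exclusion this is a combination of the cohomology groups of split tori, on which the Galois group acts trivially.

(4) For almost all split primes $\fp$, the trace of Frobenius at $\fp$ is
\[
(-1)^{n-1}\sum_{x_1\cdots x_n=t}\chi_\fp(x_1)\prod_j\varphi_\fp(1-x_j).
\]
The trace at $\overline\fp$ is the same sum with $\chi_\fp^{-1}$ in place of $\chi_\fp$ and $\overline t=1/t$ in place of $t$. Substitute $1/x_j$ for $x_j$. As $\varphi_\fp(-1)=1$, the two traces differ by the factor $\varphi_\fp(t)=1$. Hence $\rho_t^c\cong\rho_t$.
\end{proof}

\subsection{Automorphy}

\begin{theorem}\label{overQ}
Let $n\geq3$. For $s\in\Q$ outside a thin set, put $t=((s+i)/(s-i))^2$. Then $\rho_t$ extends to a strongly automorphic representation of $G_\Q$ of weight $0$, and the Zariski closure of its image contains $\SL_n$. Infinitely many twist classes of cuspidal representations of $\GL_n(\mathbb{A}_\Q)$ arise in this way.
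\end{theorem}

\begin{proof}
The pullback of $\mathcal H$ to the $s$-line still has geometric monodromy group containing $\SL_n$. By Hilbert irreducibility for $p$-adic Lie groups \cite[\S10.6]{SerMW}, the same holds for the closure of the image of $\rho_t$ when $s$ is outside a thin subset of $\Q(i)$. Such a subset meets $\Q$ in a thin set.

By Lemma \ref{family}, $\rho_t$ then extends to a strongly irreducible geometric representation of $G_\Q$. It has weights $\{0,\dots,n-1\}$, and its reduction is trivial over $\Q(i)$. So Theorem \ref{FM} applies.

Let $\fp$ be a split prime of $\Q(i)$. The complement of a thin set is $l$-adically dense for every $l$, so we can choose $s$ with $v_\fp(s+i)>0$. Then $v_\fp(t)>0$, and inertia at $\fp$ acts through the tame local monodromy of $\mathcal H$ at $0$. Hence $\rho_t$ has non-zero monodromy at $\fp$. The set of primes with non-zero monodromy is finite and is unchanged by twisting. As $\fp$ varies, we therefore obtain infinitely many twist classes.
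\end{proof}

\end{document}
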